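\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The convex distance inequality for spanning trees]{Talagrand's convex distance inequality\\ for random spanning trees}
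\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weighted uniform spanning tree of any finite network satisfies Talagrand's convex distance inequality with an absolute constant. Hence convex Lipschitz functions of the edge indicators have dimension-free Gaussian tails, and quadratic forms obey a Hanson--Wright inequality. No assumption is made on the graph or its conductances, and the functions need not be monotone.

These results follow from modified logarithmic Sobolev inequalities for a one-sided difference operator. To obtain them, we first prove a Poincar\'e inequality by localizing transfer currents. We then show that, for homogeneous measures with the stochastic covering property, such an inequality for all conditionings implies Marton's transport inequality.
\end{abstract}

\maketitle

\section{Introduction}

A convex $1$-Lipschitz function of independent bits fluctuates by $O(1)$, however many bits there are. The geometric form of this fact is Talagrand's inequality \cite{Tal95}. For a finite set $E$ and a nonempty set $A\subseteq\{0,1\}^E$, the \emph{convex distance} is
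\[
d_T(x,A)=\sup_{\alpha\in[0,\infty)^E,\ |\alpha|\le1}\ \min_{y\in A}\ \sum_{e\in E}\alpha_e\one_{x_e\ne y_e},
\]
where $|\cdot|$ is the Euclidean norm. Every product measure $\mu$ satisfies
\begin{equation}\label{eq:tal}
\mu(A)\,\E_\mu\exp\big(d_T(\cdot,A)^2/C\big)\le1
\end{equation}
with $C=4$.

Less is known under negative dependence. For strongly Rayleigh measures, Pemantle and Peres \cite{PP14} proved a bounded differences inequality, and Adamczak and Polaczyk \cite{AP21} extended it to Hamming distances with fixed weights $\alpha_e$. The strength of \eqref{eq:tal} is that the weights may depend on $x$. In \cite{AP21} this is achieved for independent bits conditioned on their sum. To our knowledge, it has remained open whether \eqref{eq:tal} holds with an absolute constant for the best known strongly Rayleigh measure, the uniform spanning tree. We show that it does.

Our last step uses an argument of Sambale and Sinulis \cite{SS21}, which builds on \cite{BG99,BLM09}. They derive two-level concentration from a modified logarithmic Sobolev inequality (mLSI) for an abstract difference operator $\Gamma$. With one-sided operators satisfying $\Gamma(g^2)\le2g\Gamma(g)$, they also obtain \eqref{eq:tal} on the symmetric group and on slices of the cube. Their framework does not require $\Gamma$ to come from a Markov chain, and we make use of this freedom.

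Let $\mu$ be a probability measure on $\{0,1\}^E$ with support $\Omega$. A \emph{slope} of $f\colon\Omega\to\R$ is a map $\alpha\colon\Omega\to[0,\infty)^E$ such that
\begin{equation}\label{eq:slope}
f(x)-f(y)\le\sum_{e\in E}\alpha_e(x)\one_{x_e\ne y_e}\qquad\text{for all }x,y\in\Omega .
\end{equation}
Let $\Gamma(f)(x)$ be the least possible value of $|\alpha(x)|$. Then $\Gamma(af+b)=a\Gamma(f)$ for $a\ge0$ and $b\in\R$, and
\begin{equation}\label{eq:chain}
\Gamma(g^2)\le2g\,\Gamma(g)\quad\text{for }g\ge0,\qquad\qquad\Gamma(d_T(\cdot,A))\le1 .
\end{equation}
The first inequality follows from $g(x)^2-g(y)^2\le2g(x)(g(x)-g(y))$. For the second, let $\alpha(x)$ attain the supremum in $d_T(x,A)$.

\subsection{Random spanning trees}
A \emph{network} is a finite connected multigraph $(V,E)$, loops allowed, with conductances $c_e>0$. We identify sets of edges with their indicator vectors. The \emph{tree measure} $\mu$ gives each spanning tree $x$ a probability proportional to $\prod_{e\in x}c_e$.

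\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the tree measure of every network satisfies \eqref{eq:tal} for all nonempty $A\subseteq\{0,1\}^E$.
\end{theorem}

We deduce this from the following two inequalities, in which $\Ent_\mu(h)=\E_\mu h\log h-\E_\mu h\log\E_\mu h$.

\begin{theorem}\label{thm:mlsi}
There is an absolute constant $\rho$ such that, for every tree measure $\mu$ and every $f\colon\Omega\to\R$,
\begin{align}
\Ent_\mu(e^f)&\le\frac\rho2\,\E_\mu\big[\Gamma(f)^2e^f\big],\label{eq:mlsi+}\\
\Ent_\mu(e^{-f})&\le\frac\rho2\,\E_\mu\big[\Gamma(f)^2\big]\,\E_\mu e^{-f}.\label{eq:mlsi-}
\end{align}
\end{theorem}

From now on $\rho$ denotes this constant. Together with \cite[Proposition~1.3]{SS21}, the theorem gives two-level concentration.

\begin{corollary}\label{cor:twolevel}
Let $\mu$ be a tree measure, and suppose that $\Gamma(f)\le g$ and $\Gamma(g)\le b$ for a function $g$ and a constant $b$. Then for all $t>0$
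\[
\mu(|f-\E_\mu f|\ge t)\le2\exp\Big(-\frac1{4\rho}\min\Big(\frac{t^2}{2\E_\mu g^2},\frac tb\Big)\Big).
\]
\end{corollary}

For tree measures, \cite{PP14} gives Hamming-Lipschitz functions a variance proxy of order $|V|$. The same order follows from the mLSIs for exchange walks of Hermon and Salez \cite{HS23} and of Cryan, Guo and Mousa \cite{CGM21}. It also appears in the recent extension to matrix-valued functions by Ercan \cite{Er26}.

To get \eqref{eq:tal} from such a walk, the criterion of \cite{AP21} asks that every coordinate change, in every state, at a rate bounded by a multiple of the entropy decay rate. The walk of \cite{CGM21}, which resamples each tree edge at rate one, controls deletions in this way. That suffices for the upper tail of increasing convex functions, but insertions are not controlled. For example, if a triangle and an $n$-cycle share a vertex, the entropy decay rate stays bounded, while the missing edge of the long cycle is inserted at rate $(n-1)/2$. Our proof does not construct a walk satisfying the criterion. It uses \eqref{eq:slope} also for trees that are far apart.

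\subsection{Poincar\'e and transport inequalities}
The main step is a variance bound.

\begin{theorem}\label{thm:poincare}
There is an absolute constant $C_P$ such that $\Var_\mu(f)\le C_P\,\E_\mu\Gamma(f)^2$ for every tree measure $\mu$ and every $f\colon\Omega\to\R$.
\end{theorem}

A Poincar\'e inequality normally yields only exponential tails; see \cite{AS19} for the convex setting. We gain more because the inequality survives conditioning. A \emph{pinning} of $\mu$ with \emph{free set} $R\subseteq E$ is obtained by conditioning on values, of positive probability, of all coordinates outside $R$. In particular, $\mu$ is a pinning of itself. A pinning of a tree measure, restricted to $R$, is the tree measure of a minor.

We say that $\mu$ has the \emph{exchange property} if the following holds for every pinning $\nu$ and every $e$ with $0<\nu(x_e=1)<1$. There is a coupling $(X^1,X^0)$ of $\nu(\cdot\mid x_e=1)$ and $\nu(\cdot\mid x_e=0)$ in which $X^0$ arises from $X^1$ by removing $e$ and adding one other element. For measures on sets of a fixed size, this is the stochastic covering property of \cite{PP14}. It holds for homogeneous strongly Rayleigh measures, and in particular for tree measures \cite{FM92,BBL09,PP14}.

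Write $H(\cdot\,|\,\cdot)$ for relative entropy. Marton's transport cost \cite{Mar96} is given by
\[
\cT(\nu,\nu')^2=\min\ \E\sum_{e\in E}\P(X_e\ne Y_e\mid X)^2,
\]
where the minimum is over all couplings of $X\sim\nu$ and $Y\sim\nu'$. It is not symmetric.

\begin{theorem}\label{thm:transport}
Let $\mu$ be a probability measure on $\{0,1\}^E$ with the exchange property. Suppose that $\Var_{\mu'}(f)\le C_P\,\E_{\mu'}|\alpha|^2$ for every pinning $\mu'$, every function $f$ on $\supp\mu'$ and every slope $\alpha$ of $f$. Then every probability measure $\nu$ on $\Omega$ satisfies
\[
\max\big(\cT(\nu,\mu)^2,\ \cT(\mu,\nu)^2\big)\le250\,(C_P+1)\,H(\nu\,|\,\mu).
\]
In particular, all tree measures satisfy this inequality with an absolute constant.
\end{theorem}

Theorem~\ref{thm:transport} reduces \eqref{eq:tal} for all homogeneous strongly Rayleigh measures to a variance bound. We do not prove that bound in general, since our proof of Theorem~\ref{thm:poincare} uses potential theory on the graph. Our constants are large, and we have not optimized them.

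\subsection{Outline}
Section~\ref{sec:app} treats convex functions, quadratic forms and spanning forests of infinite graphs. All proofs are in Section~\ref{sec:proofs}. We prove Theorem~\ref{thm:poincare} in Sections~\ref{ss:neg}--\ref{ss:poincare}, Theorem~\ref{thm:transport} in Section~\ref{ss:transport}, and the remaining statements in Section~\ref{ss:entropy}.

\section{Applications}\label{sec:app}

Let $\mu$ be a tree measure, and put $p_e=\mu(x_e=1)$ and $v_e=p_e(1-p_e)$.

\subsection{Convex functions}

\begin{proposition}\label{prop:convex}
If $f\colon\R^E\to\R$ is convex and $L$-Lipschitz for the Euclidean norm, then for all $t>0$
\[
\mu(|f-\E_\mu f|\ge t)\le2\exp\Big(-\frac{t^2}{2\rho L^2}\Big).
\]
\end{proposition}

\begin{example}
Let $(a_e)_{e\in E}$ be vectors in a normed space and $f(x)=\|\sum_e(x_e-p_e)a_e\|$. One may take for $L^2$ the weak variance $\sup_\phi\sum_e\phi(a_e)^2$, where $\phi$ runs over the dual unit ball. Thus the Euclidean distance from $x-p$ to any fixed subspace has a bounded variance proxy. On a simple graph, so does the operator norm of the centered adjacency matrix of the tree. For the latter function, the bounded differences inequalities of \cite{PP14,AP21} give a proxy of order $|V|$.
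\end{example}

\subsection{Quadratic forms}
Adamczak \cite{Ad15} showed that convex concentration implies a Hanson--Wright inequality. Corollary~\ref{cor:twolevel} gives a version whose Gaussian term takes the edge variances into account.

\begin{proposition}\label{prop:HW}
Let $A$ be a symmetric $E\times E$ matrix, $Q(x)=\langle x-p,A(x-p)\rangle$ and $\sigma^2=\sum_{e,j}v_eA_{ej}^2$. Then for all $t>0$
\[
\mu(|Q-\E_\mu Q|\ge t)\le4\exp\Big(-\frac1{16\rho}\min\Big(\frac{t^2}{16\sigma^2},\frac t{\|A\|_{\mathrm{op}}}\Big)\Big).
\]
\end{proposition}

We always have $\sigma^2\le\|A\|_{\mathrm{HS}}^2/4$. For the uniform spanning tree of the complete graph, $\sigma^2\le2\|A\|_{\mathrm{HS}}^2/|V|$.

\subsection{Spanning forests}
The free and wired spanning forests of an infinite, connected, locally finite network are weak limits of tree measures \cite[Chapter~10]{LP16}.

\begin{proposition}\label{prop:forest}
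The marginal of either forest on any finite set of edges satisfies \eqref{eq:tal} with the constant of Theorem~\ref{thm:main}.
\end{proposition}

\section{Proofs and auxiliary results}\label{sec:proofs}

The letter $C$ denotes absolute constants which may change from line to line. Until the end of Section~\ref{ss:poincare}, $\mu$ is the tree measure of a network with $|V|\ge2$ (the case $|V|=1$ is trivial). There we write $\E=\E_\mu$ and
\[
\xi_e(x)=|x_e-p_e|,\qquad\text{so that}\qquad\E\xi_e=2v_e .
\]

An induction on the number of edges reduces Theorem~\ref{thm:poincare} to a bound on the covariance of $f$ with linear functions. To prove that bound, we split each $x_\ell-p_\ell$ into two local terms and a remainder. The remainders are small and nearly orthogonal. The covariance of $f$ with a local term involves the slope only on a neighborhood of $\ell$, and these neighborhoods overlap little.

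\subsection{Negative dependence}\label{ss:neg}
Let $\nu$ be any measure with the exchange property. For $j\ne e$, the quantity $-\Cov_\nu(x_e,x_j)$ equals $\Var_\nu(x_e)$ times the probability that the coupling for $e$ adds $j$. Hence $\sum_j|\Cov_\nu(x_e,x_j)|=2\Var_\nu(x_e)$, and
\begin{equation}\label{eq:linvar}
\Var_\nu\Big(\sum_ew_ex_e\Big)\le2\sum_ew_e^2\Var_\nu(x_e)\qquad\text{for all }w\in\R^E .
\end{equation}

Call $N$ a \emph{load function} if $N=1+\sum_e\kappa_e\xi_e$ with constants $\kappa_e\in[0,2]$.

\begin{lemma}\label{lem:load}
Let $N$ be a load function and $\nu$ a pinning of $\mu$. Then $\E_\nu[N\mid x_\ell]\le5\E_\nu N$ for every edge $\ell$, and $\E_\nu N^i\le C(\E_\nu N)^i$ for $1\le i\le8$. Consequently $\E[\xi_\ell N^7]\le Cv_\ell(\E N)^7$.
\end{lemma}

\begin{proof}
An exchange changes $N$ by at most $4$, and $N\ge1$. This gives the first claim.

Each $\xi_e$ is a monotone function of $x_e$. Split $N-1$ into the sum of its increasing terms and the sum of the others, and let $S$ be either sum. Tree measures are negatively associated \cite{FM92,BBL09}, and $e^y\le1+2y$ on $[0,1]$. Taking the product over the terms of $S$, we get
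\[
\E_\nu e^{S/2}\le\prod(1+\kappa_e\E_\nu\xi_e)\le\exp(\E_\nu S).
\]
So $\nu(S\ge2\E_\nu S+t)\le e^{-t/2}$, which gives the second claim. For the last one, condition on $x_\ell$ and apply the first two.
\end{proof}

\subsection{Scores}\label{ss:scores}
We use the exterior algebra description of determinantal measures from Lyons \cite{Ly03}. Orient each edge $e$ from $e^-$ to $e^+$. For $\gamma\colon V\to\R$ set
\[
d\gamma(e)=\sqrt{c_e}\,\big(\gamma(e^-)-\gamma(e^+)\big).
\]
Let $\cS\subseteq\R^E$ be the range of $d$, which has dimension $D=|V|-1$. Let $\Pi$ be the orthogonal projection onto $\cS$. Standard basis vectors are denoted by $\delta_e$.

The space $\bigwedge^D\R^E$ has an orthonormal basis indexed by the $D$-subsets of $E$. Let $\psi$ be the wedge product of an orthonormal basis of $\cS$. By the matrix-tree and transfer current theorems \cite{BP93,Ly03},
\[
\psi(x)^2=\mu(x)\ \text{ for every $D$-subset $x$},\qquad\qquad p_e=\Pi_{ee}=|\Pi\delta_e|^2 .
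\]
An antisymmetric matrix $M$ induces the antisymmetric operator
\[
\widehat M(b_1\wedge\dots\wedge b_D)=\sum_ib_1\wedge\dots\wedge Mb_i\wedge\dots\wedge b_D .
\]
For $\ell\in E$ and $u\in\cS$, put $M_{\ell,u}=\delta_\ell u^{\mathsf T}-u\delta_\ell^{\mathsf T}$ and define the \emph{score}
\[
s_{\ell,u}(x)=(\widehat M_{\ell,u}\psi)(x)/\psi(x),\qquad x\in\Omega .
\]
It is linear in $u$. The matrix $M_{\ell,u}$ does not depend on the coordinate $u(\ell)$, and we write $|u|_\ell^2=\sum_{j\ne\ell}u(j)^2$.

\begin{lemma}\label{lem:score}
\begin{enumerate}
\item We have $s_{\ell,\Pi\delta_\ell}=x_\ell-p_\ell$. In general, $s_{\ell,u}(x)=-u(\ell)$ if $x_\ell=0$, and
\[
s_{\ell,u}(x)=c_\ell^{-1/2}\langle u,d\one_W\rangle-u(\ell)\qquad\text{if }x_\ell=1,
\]
where $W$ is the vertex set of the component of $x\setminus\{\ell\}$ containing $\ell^-$.
\item For any vectors $u_\ell\in\cS$, the function $s=\sum_\ell s_{\ell,u_\ell}$ satisfies $\E s=0$ and $\E s^2\le2\sum_\ell|u_\ell|_\ell^2$.
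\item Let $u\in\cS$ be supported in a set $B\ni\ell$, and let $\nu$ be a pinning with free set $B$. If $|g(x)-g(y)|\le L$ whenever $x,y\in\supp\nu$ differ in two coordinates, then
\[
|\E_\nu[g\,s_{\ell,u}]|\le L\,|u|_\ell\sqrt{\Var_\nu(x_\ell)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $x\in\Omega$. For $i\in x$, let $b_i=c_i^{-1/2}d\one_{W_i}$, where $W_i$ is the component of $x\setminus\{i\}$ containing $i^-$. Then $b_i(j)=\one_{i=j}$ for $i,j\in x$. So the $b_i$ form a basis of $\cS$, their wedge product is $\psi/\psi(x)$, and $u=\sum_{i\in x}u(i)b_i$. It follows that
\[
s_{\ell,u}(x)=\sum_{i\in x}(M_{\ell,u}b_i)(i)=\sum_{i\in x}\one_{i=\ell}\langle u,b_i\rangle-u(\ell).
\]
This is the general formula. For $u=\Pi\delta_\ell$ and $\ell\in x$, we have $\langle u,b_\ell\rangle=b_\ell(\ell)=1$.

(2) Let $M=\sum_\ell M_{\ell,u_\ell}$, so that $\|M\|_{\mathrm{HS}}^2\le4\sum_\ell|u_\ell|_\ell^2$. Antisymmetry gives $\E s=\langle\psi,\widehat M\psi\rangle=0$. Write $\psi=b_1\wedge\dots\wedge b_D$, now with orthonormal $b_i$. Since $\langle b_i,Mb_i\rangle=0$, we may replace $Mb_i$ by $(I-\Pi)Mb_i$ in the expansion of $\widehat M\psi$. The $D$ terms are then orthogonal, and
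\[
\E s^2\le|\widehat M\psi|^2=\|(I-\Pi)M\Pi\|_{\mathrm{HS}}^2\le\tfrac12\|M\|_{\mathrm{HS}}^2 .
\]

(3) Let $M=M_{\ell,u}$. This matrix has rank at most two, and its nonzero eigenvalues are $\pm\mathrm i|u|_\ell$. Hence $\|\widehat M\|_{\mathrm{op}}\le|u|_\ell$. An entry $\widehat M_{xy}$ vanishes unless $x$ and $y$ differ exactly in $\ell$ and one other element of $B$. Let $\psi_\nu$ be the restriction of $\psi$ to $\supp\nu$, normalized to unit length. Then $\widehat M\psi_\nu=s_{\ell,u}\psi_\nu$ on $\supp\nu$.

With $x$ and $y$ ranging over $\supp\nu$, define
\[
F(t)=\sum_{x_\ell=1,\ y_\ell=0}e^{\mathrm it(g(x)-g(y))}\,\psi_\nu(x)\widehat M_{xy}\psi_\nu(y),\qquad t\in\R .
\]
Antisymmetry gives $F'(0)=\mathrm i\,\E_\nu[g\,s_{\ell,u}]$. The operator norm bound gives $|F(t)|\le|u|_\ell\sqrt{\Var_\nu(x_\ell)}$. All frequencies of $F$ lie in $[-L,L]$, so Bernstein's inequality for functions of exponential type yields $|F'(0)|\le L\sup_t|F(t)|$.
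\end{proof}

\subsection{Covariance with a local score}
For $\lambda>0$ put $\Phi_\lambda(t)=\lambda^{-1/2}t^{3/2}\one_{t>\lambda}$. In the next lemma, the factor $N^{-2}$ will compensate for the overlap of the sets $B$. Since the exponent $3/2$ is less than $2$, we will be able to sum over dyadic values of $\lambda$, as in the Marcinkiewicz interpolation theorem.

\begin{lemma}\label{lem:local}
Let $u\in\cS$ be supported in $B\ni\ell$, and assume that $|u|_\ell^2\le2v_\ell$ and $|s_{\ell,u}|\le2\xi_\ell$. Then for every $f$ with slope $\alpha$, every load function $N$ and every $\lambda>0$,
\[
|\E[f\,s_{\ell,u}]|\le C\lambda v_\ell(\E N)^7+C\,\E\Big[\frac{\xi_\ell}{N^2}\sum_{j\in B}\Phi_\lambda(\alpha_j)\Big].
\]
\end{lemma}

\begin{proof}
Condition on the coordinates outside $B$, and call the resulting pinning $\nu$. Put $\bar N=\E_\nu N\ge1$ and $L=\lambda\bar N^4$. On $\supp\nu$ define
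\[
f_1(x)=\min_{y\in\supp\nu}\Big(f(y)+L\sum_e\one_{x_e\ne y_e}\Big),\qquad f_2=f-f_1 .
\]
The function $f_1$ changes by at most $2L$ under an exchange. By \eqref{eq:slope},
\begin{equation}\label{eq:f2}
0\le f_2\le\sum_{j\in B}(\alpha_j-L)_+ .
\end{equation}

Lemma~\ref{lem:score}(3) bounds $|\E_\nu[f_1s_{\ell,u}]|$ by $2\lambda\bar N^4\sqrt{2v_\ell\Var_\nu(x_\ell)}$. The average of $\Var_\nu(x_\ell)$ over $\nu$ is at most $v_\ell$. Hence the Cauchy--Schwarz and Jensen inequalities and Lemma~\ref{lem:load} give
\begin{equation}\label{eq:f1}
|\E[f_1s_{\ell,u}]|\le2\sqrt2\,\lambda v_\ell(\E N^8)^{1/2}\le C\lambda v_\ell(\E N)^7 .
\end{equation}

We turn to $f_2$. Let $\beta=\max_{j\in B}\alpha_j\one_{\alpha_j>\lambda}$. If $x,y\in\supp\nu$ differ in two coordinates, then
\begin{equation}\label{eq:beta}
f_2(x)-f_2(y)\le4\beta(x).
\end{equation}
Indeed, if $\max_{j\in B}\alpha_j(x)\le L$, then $f_2(x)=0$. Otherwise this maximum equals $\beta(x)>L$, and the difference is at most $2\beta(x)+2L$.

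Let $\nu'$ be obtained from $\nu$ by also conditioning on $x_\ell$. Suppose that $\xi_e$ takes two values $a>a'\ge0$ under $\nu'$, and let $S=\{\xi_e=a\}$. The exchange property and \eqref{eq:beta} give
\[
\Cov_{\nu'}(f_2,\xi_e)=(a-a')\,\nu'(S)\nu'(S^c)\big(\E_{\nu'}[f_2\mid S]-\E_{\nu'}[f_2\mid S^c]\big)\le4\E_{\nu'}[\beta\xi_e].
\]
The bound is trivial if $\xi_e$ is constant. Thus $\Cov_{\nu'}(f_2,N)\le4\E_{\nu'}[\beta N]$.

Put $N'=\E_{\nu'}N$, which lies in $[1,5\bar N]$ by Lemma~\ref{lem:load}. Then
\[
\E_{\nu'}[f_2\one_{N>2N'}]\le\frac{\E_{\nu'}[f_2N]}{2N'}\le\frac12\E_{\nu'}f_2+2\E_{\nu'}[\beta N],
\]
and therefore
\[
\E_{\nu'}f_2\le2\E_{\nu'}[f_2\one_{N\le10\bar N}]+4\E_{\nu'}[\beta N].
\]
On $\{N\le10\bar N\}$ we have $(t-L)_+\le\bar N^{-2}\Phi_\lambda(t)\le100N^{-2}\Phi_\lambda(t)$ for all $t\ge0$. Distinguishing the cases $\beta\le\lambda N^6$ and $\beta>\lambda N^6$ shows that $\beta N\le\lambda N^7+N^{-2}\Phi_\lambda(\beta)$. With \eqref{eq:f2} we obtain
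\[
\E_{\nu'}f_2\le\E_{\nu'}\Big[4\lambda N^7+204\,N^{-2}\sum_{j\in B}\Phi_\lambda(\alpha_j)\Big].
\]
Multiply by $\xi_\ell$, which is constant under $\nu'$, and average over $\nu'$. Since $|\E[f_2s_{\ell,u}]|\le2\E[\xi_\ell f_2]$, the claim follows from Lemma~\ref{lem:load} and \eqref{eq:f1}.
\end{proof}

\subsection{Localizing the transfer currents}
Schild, Rao and Srivastava \cite{SRS18} showed that electrical flows are localized on average, up to logarithmic factors. We need a different statement, which allows a small error in $\ell^2$ and loses no logarithm. We obtain it by grounding a few vertices and truncating the resulting potentials.

Fix $\tau=1/512$. Let $Z\subseteq V$ be nonempty, and consider the random walk which chooses edges in proportion to their conductances. Let $h_a(z)$ be the probability that the walk started at $z$ visits $a$ strictly before its first visit to $Z$, where time zero counts as a visit. In particular, $h_a=0$ for $a\in Z$, and $h_a(a)=1$ otherwise. Define
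\[
B_a=\{j\in E:\max(h_a(j^-),h_a(j^+))>\tau\}.
\]

Let $\Pi^Z$ be the orthogonal projection onto $\{d\gamma:\gamma|_Z=0\}\subseteq\cS$, and put $\eta_e=p_e-\Pi^Z_{ee}$. The matrix $\Pi-\Pi^Z$ is a projection of rank $|Z|-1$. As in Foster's theorem, this gives
\begin{equation}\label{eq:foster}
\eta_e=|(\Pi-\Pi^Z)\delta_e|^2\ge0,\qquad\sum_e\eta_e=|Z|-1 .
\end{equation}

\begin{lemma}\label{lem:split}
Let $\ell$ be an edge with distinct endpoints $a=\ell^-$ and $b=\ell^+$. There is a decomposition $\Pi\delta_\ell=u_{\ell,a}+u_{\ell,b}+u_\ell^*$ into elements of $\cS$ such that
\[
|u_\ell^*|_\ell^2\le2\eta_\ell+8\tau v_\ell .
\]
Moreover, for $z\in\{a,b\}$, the vector $u_{\ell,z}$ either vanishes or satisfies the hypotheses of Lemma~\ref{lem:local} with $B=B_z$.
\end{lemma}

\begin{proof}
If $\eta_\ell>v_\ell$, take $u_\ell^*=\Pi\delta_\ell$ and note that $|\Pi\delta_\ell|_\ell^2=v_\ell$. Assume from now on that $\eta_\ell\le v_\ell$. Then $\tilde p=\Pi^Z_{\ell\ell}$ and $\tilde q=1-\tilde p$ satisfy
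\begin{equation}\label{eq:tilde}
\tilde p\le p_\ell,\qquad\tilde q\le2(1-p_\ell),\qquad\tilde p\tilde q\le2v_\ell .
\end{equation}

Let $\Delta=d^*d$ be the Laplacian, and let $\Delta'$ be the Laplacian with $\ell$ deleted. Let $\varphi$ vanish on $Z$ and satisfy $\Delta\varphi=\delta_a-\delta_b$ off $Z$. Then $\Pi^Z\delta_\ell=\sqrt{c_\ell}\,d\varphi$. With $r=\varphi(a)-\varphi(b)$, we have
\begin{equation}\label{eq:pot}
\tilde p=c_\ell r,\qquad\Delta'\varphi=\tilde q\,(\delta_a-\delta_b)\quad\text{off }Z .
\end{equation}
The Green function $G$ of $\Delta$ with zero boundary values on $Z$ is symmetric, and $G(\cdot,a)=G(a,a)h_a$. Since $\varphi=G(\cdot,a)-G(\cdot,b)$, we get $\varphi(b)\le0\le\varphi(a)$. The maximum principle now gives
\begin{equation}\label{eq:max}
-rh_b\le\varphi(b)h_b\le\varphi\le\varphi(a)h_a\le rh_a .
\end{equation}

Put
\[
\varphi_a=(\varphi-\tau r)_+,\qquad\varphi_b=-(-\varphi-\tau r)_+,\qquad\varphi_0=\varphi-\varphi_a-\varphi_b ,
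\]
and define
\[
u_{\ell,z}=\sqrt{c_\ell}\,d\varphi_z\quad(z=a,b),\qquad u_\ell^*=(\Pi-\Pi^Z)\delta_\ell+\sqrt{c_\ell}\,d\varphi_0 .
\]
By \eqref{eq:max}, $u_{\ell,z}$ is supported in $B_z$. If it is nonzero, then $z\notin Z$, and so $\ell\in B_z$.

Each $\gamma\in\{\varphi_a,\varphi_b,\varphi_0\}$ is a nondecreasing $1$-Lipschitz function of $\varphi$ and vanishes on $Z$. Hence \eqref{eq:pot} gives
\[
|d\gamma|_\ell^2\le\sum_{j\ne\ell}d\gamma(j)\,d\varphi(j)=\langle\gamma,\Delta'\varphi\rangle=\tilde q\,(\gamma(a)-\gamma(b)).
\]
Here $\gamma(a)-\gamma(b)$ lies in $[0,r]$, and it is at most $2\tau r$ for $\gamma=\varphi_0$. Together with \eqref{eq:foster} and \eqref{eq:tilde}, this proves $|u_{\ell,z}|_\ell^2\le2v_\ell$ and the bound on $u_\ell^*$.

It remains to bound the scores. We treat $s=s_{\ell,u_{\ell,a}}$; the argument for $b$ is the same with signs reversed. We use Lemma~\ref{lem:score}(1). If $x_\ell=0$, then $|s(x)|\le c_\ell r=\tilde p$. If $x_\ell=1$, then
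\[
s(x)=\sum_{z\in W}\Delta'\varphi_a(z).
\]
Where $\varphi_a(z)=0$, we have $\Delta'\varphi_a(z)\le0$. Where $\varphi_a(z)>0$, we have $z\notin Z$ and $\Delta'\varphi_a(z)\le\Delta'\varphi(z)$. Thus $\Delta'\varphi_a\le\tilde q\delta_a$ on all of $V$. Since $\Delta'\varphi_a$ sums to zero, its sum over any set lies in $[-\tilde q,\tilde q]$. By \eqref{eq:tilde}, we get $|s|\le2\xi_\ell$ in both cases.
\end{proof}

For a measure $\zeta$ on $V$, put $U\zeta(a)=\sum_z\zeta(z)h_z(a)$. This is the expected $\zeta$-mass of the set of vertices which the walk from $a$ visits before reaching $Z$.

\begin{lemma}\label{lem:walk}
\begin{enumerate}
\item For every nonempty $Z$, every measure $\zeta$ on $V$ and every edge $j$,
\[
\sum_{a:\,j\in B_a}\frac{\zeta(a)}{(1+U\zeta(a))^2}\le\frac2\tau .
\]
\item For every nonzero measure $m$ on $V$, there is a nonempty set $Z$ such that
\[
|Z|-1\le2\tau\,m(V),\qquad\sum_am(a)\big(1+2Um(a)\big)^7\le C\,m(V).
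\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start the walk at $z$. Let $a_1,a_2,\dots$ be the distinct vertices visited before $Z$, in the order of their first visits, and put $t_i=\sum_{i'\ge i}\zeta(a_{i'})$. Let $Y_{a_i}$ be the $\zeta$-mass of the set visited from the first visit to $a_i$ onwards, before reaching $Z$. Then $Y_{a_i}\ge t_i$, so
\[
\sum_i\frac{\zeta(a_i)}{(1+Y_{a_i})^2}\le\sum_i\frac{t_i-t_{i+1}}{(1+t_i)^2}\le\int_0^\infty\frac{dt}{(1+t)^2}=1 .
\]
Take expectations. The strong Markov property and Jensen's inequality give
\[
\sum_a\frac{\zeta(a)h_a(z)}{(1+U\zeta(a))^2}\le1 .
\]
Apply this to both endpoints of $j$.

(2) Let $Z$ contain one fixed vertex, and each other vertex $z$ independently with probability $1-e^{-\tau m(z)}$. The mean of $|Z|-1$ is at most $\tau m(V)$.

Run an independent walk from $a$, and let $Y$ be the $m$-mass of the set it visits before $Z$. Given the path, the event $Y>t$ requires $Z$ to avoid the shortest initial segment whose vertex set has mass greater than $t$. Hence $\P(Y>t)\le e^{-\tau t}$. Since $Um(a)$ is the conditional mean of $Y$ given $Z$, the mean of $(1+2Um(a))^7$ is at most an absolute constant $C'$. Therefore
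\[
\frac{|Z|-1}{\tau m(V)}+\frac{\sum_am(a)(1+2Um(a))^7}{C'm(V)}
\]
has mean at most $2$, and we choose an outcome where it is at most $2$.
\end{proof}

\subsection{The Poincar\'e inequality}\label{ss:poincare}

\begin{proposition}\label{prop:cov}
There is an absolute constant $C_0$ such that every $f$ with slope $\alpha$ satisfies
\[
\sum_{\ell:\,v_\ell>0}\frac{\Cov_\mu(f,x_\ell)^2}{v_\ell}\le\frac12\Var_\mu(f)+C_0\,\E|\alpha|^2 .
\]
\end{proposition}

\begin{proof}
For $v_\ell>0$ put $w_\ell=\Cov_\mu(f,x_\ell)/v_\ell$. The left-hand side is
\[
\sigma^2:=\sum_\ell v_\ell w_\ell^2=\sum_\ell w_\ell\,\E[f\,(x_\ell-p_\ell)].
\]
For $k\in\mathbb Z$, let
\[
F_k=\{\ell:v_\ell>0,\ 2^{k-1}<|w_\ell|\le2^k\},\qquad M_k=\sum_{\ell\in F_k}v_\ell .
\]
These sets contain no loops, and $\sum_k4^kM_k\le4\sigma^2$.

For each nonempty $F_k$, choose $Z_k$ by applying Lemma~\ref{lem:walk}(2) to the measure
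\[
m_k(z)=\sum_{\ell\in F_k,\ \ell\ni z}v_\ell ,
\]
which has total mass $2M_k$. Apply Lemma~\ref{lem:split} with $Z=Z_k$ to every $\ell\in F_k$. By Lemma~\ref{lem:score}(1),
\begin{equation}\label{eq:decomp}
\sigma^2=\E[f\,s^*]+\sum_k\sum_{\ell\in F_k}\sum_{a\in\ell}w_\ell\,\E[f\,s_{\ell,u_{\ell,a}}],\qquad s^*=\sum_k\sum_{\ell\in F_k}w_\ell\,s_{\ell,u_\ell^*}.
\end{equation}

\emph{The remainder.} By \eqref{eq:foster},
\[
\sum_{\ell\in F_k}|u_\ell^*|_\ell^2\le2(|Z_k|-1)+8\tau M_k\le16\tau M_k .
\]
Lemma~\ref{lem:score}(2) gives $\E s^*=0$ and $\E(s^*)^2\le128\tau\sigma^2=\sigma^2/4$. Thus
\begin{equation}\label{eq:rem}
\E[f\,s^*]\le\tfrac12\sigma\sqrt{\Var_\mu(f)} .
\end{equation}

\emph{The local terms.} Fix $k$, and let $h_a$, $B_a$ and $U$ refer to $Z_k$. Define
\[
\zeta_x(z)=\sum_{\ell\in F_k,\ \ell\ni z}\xi_\ell(x),\qquad N_a(x)=1+U\zeta_x(a).
\]
Then $N_a$ is a load function, with $\kappa_\ell=h_{\ell^-}(a)+h_{\ell^+}(a)$ for $\ell\in F_k$ and $\kappa_\ell=0$ otherwise. Its mean is $1+2Um_k(a)$. By Lemma~\ref{lem:walk}, for every $x\in\Omega$ and $j\in E$,
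\[
\sum_{\ell\in F_k}\sum_{a\in\ell}v_\ell(\E N_a)^7\le CM_k,\qquad
\sum_{\ell\in F_k}\sum_{a\in\ell}\frac{\xi_\ell(x)}{N_a(x)^2}\one_{j\in B_a}\le\frac2\tau .
\]

Let $\theta>0$, and apply Lemma~\ref{lem:local} with $B=B_a$, $N=N_a$ and $\lambda=\theta2^k$. The triple sum in \eqref{eq:decomp} is at most
\[
C\sum_k\Big(\theta4^kM_k+\sum_j\E\big[2^k\Phi_{\theta2^k}(\alpha_j)\big]\Big)\le C\Big(\theta\sigma^2+\frac1\theta\E|\alpha|^2\Big).
\]
In the last step we used that, for $t\ge0$,
\[
\sum_{k\in\mathbb Z}2^k\Phi_{\theta2^k}(t)=\theta^{-1/2}t^{3/2}\sum_{k:\,2^k<t/\theta}2^{k/2}\le\frac{4t^2}\theta .
\]
Optimizing over $\theta$ and adding \eqref{eq:rem}, we obtain
\[
\sigma\le\tfrac12\sqrt{\Var_\mu(f)}+C\sqrt{\E|\alpha|^2}.
\]
The claim follows by squaring.
\end{proof}

The last step is an induction in the style of the martingale method of Lu and Yau \cite{LY93}.

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
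We show by induction on $n=|E|$ that $\Var_\mu(f)\le2C_0\E|\alpha|^2$ for every slope $\alpha$ of $f$. This is trivial for $n=0$. Conditioning on $x_e$ gives the tree measure of a network with $n-1$ edges, and $(\alpha_j)_{j\ne e}$ is a slope of the restriction of $f$. Hence
\[
\Var_\mu(f)\le\frac{\Cov_\mu(f,x_e)^2}{v_e}+2C_0\,\E\big[|\alpha|^2-\alpha_e^2\big],
\]
where the first term is absent if $v_e=0$. Summing over $e$ and using Proposition~\ref{prop:cov}, we get
\[
(n-\tfrac12)\Var_\mu(f)\le\big(C_0+2C_0(n-1)\big)\E|\alpha|^2=2C_0(n-\tfrac12)\E|\alpha|^2.\qedhere
\]
\end{proof}

\subsection{From variance to transport}\label{ss:transport}
In this subsection $\mu$ is any measure as in Theorem~\ref{thm:transport}. We first record two standard properties of $\cT$.

First, $\cT(\nu,\nu'')\le\cT(\nu,\nu')+\cT(\nu',\nu'')$. To see this, glue two optimal couplings into a Markov chain $(X,X',X'')$. Then
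\[
\P(X_e\ne X''_e\mid X)\le\P(X_e\ne X'_e\mid X)+\E\big[\P(X'_e\ne X''_e\mid X')\mid X\big],
\]
and the Minkowski and Jensen inequalities apply.

Second, if $h=d\nu/d\mu$, a maximal coupling gives
\begin{equation}\label{eq:apriori}
\cT(\nu,\mu)^2+\cT(\mu,\nu)^2\le|E|\,\E_\mu\frac{(h-1)^2}{\max(1,h)}\le2|E|\,H(\nu\,|\,\mu).
\end{equation}

A \emph{flow} is a nonnegative function $J(x,y)$ of two configurations. We write
\[
\dv J(y)=\sum_x\big(J(x,y)-J(y,x)\big),\qquad J_e(x)=\sum_yJ(x,y)\one_{x_e\ne y_e}.
\]
Put $\|J\|_1=\sum_{x,e}J_e(x)$. For a flow on $\supp\nu$, put $\|J\|_\nu^2=\sum_{x,e}J_e(x)^2/\nu(x)$.

\begin{lemma}\label{lem:flow}
Let $\mu'$ be a pinning of $\mu$, and let $\E_{\mu'}s=0$. There is a flow $J$ on $\supp\mu'$ with $\dv J=s\mu'$ and $\|J\|_{\mu'}^2\le C_P\,\E_{\mu'}s^2$.
\end{lemma}

\begin{proof}
The flows with divergence $s\mu'$ form a nonempty polyhedron. So do their images $(J_e(x)/\mu'(x))_{x,e}$ in $L^2(\mu';\R^E)$. Let $\alpha$ be the image of least norm. By convexity and linear programming duality,
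\[
\E_{\mu'}|\alpha|^2=\min_{\dv J=s\mu'}\ \sum_{x,y}J(x,y)\sum_e\alpha_e(x)\one_{x_e\ne y_e}=\max_f\ \E_{\mu'}[-fs],
\]
where the maximum is over all $f$ which have $\alpha$ as a slope. By hypothesis, the right-hand side is at most $(C_P\,\E_{\mu'}|\alpha|^2\,\E_{\mu'}s^2)^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:path}
Let $(m_t)_{0\le t\le t_0}$ be a $C^1$ path of probability measures with support $\Omega$. Let $J^t$ and $\tilde J^t$ be flows, continuous in $t$, with $\frac d{dt}m_t=\dv(J^t+\tilde J^t)$. Then
\[
\cT(m_0,m_{t_0})^2\le2t_0\int_0^{t_0}\|J^t\|_{m_t}^2\,dt+2\int_0^{t_0}\|\tilde J^t\|_1\,dt .
\]
\end{lemma}

\begin{proof}
Let $(Y_t)$ be the Markov chain with initial law $m_0$ and jump rates $(J^t+\tilde J^t)(x,y)/m_t(x)$. By the forward equation, $Y_t\sim m_t$. Given $Y_0$, the expected number of jumps that change coordinate $e$ is $a_e+\tilde a_e$, where
\[
a_e=\int_0^{t_0}\E\Big[\frac{J^t_e(Y_t)}{m_t(Y_t)}\Bigm|Y_0\Big]\,dt
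\]
and $\tilde a_e$ is defined in the same way from $\tilde J^t$. The square of the conditional probability that $Y_0$ and $Y_{t_0}$ differ at $e$ is therefore at most
\[
\min(1,a_e+\tilde a_e)^2\le2a_e^2+2\tilde a_e .
\]
Sum over $e$, take expectations, and apply Jensen's inequality to $a_e^2$.
\end{proof}

The next proof uses the process that reveals coordinates in a random order; see Chen and Eldan \cite{CE22} for its use in functional inequalities. We run it for a bounded time only.

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Let $K$ be the least constant such that the asserted inequality, with $K$ in place of $250(C_P+1)$, holds for all pinnings of $\mu$. By \eqref{eq:apriori}, $K$ is finite.

Fix $\nu$ and write $H=H(\nu\,|\,\mu)$. Sample $X\sim\nu$, and reveal its coordinates at independent exponential times of rate one. Let $R_t$ be the set of coordinates still hidden at time $t$. Let $\mu_t$ and $\nu_t$ be $\mu$ and $\nu$ conditioned on the revealed values, and put $m_t=\E\mu_t$. Then $m_0=\mu$, $m_t\ge e^{-|E|t}\mu$ and $\E\nu_t=\nu$. Set $\varepsilon=1/8$ and $t_0=\log8$. The set $R=R_{t_0}$ is independent of $X$ and contains each coordinate independently with probability $\varepsilon$.

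\emph{Step 1: transport between $\mu$ and $m_{t_0}$.} In this step, let
\[
p_e=\mu_t(x_e=1),\qquad v_e=p_e(1-p_e),\qquad u_e=\nu_t(x_e=1)-p_e .
\]
If $v_e=0$ then $u_e=0$, and such $e$ are omitted from all sums. Revealing coordinate $e$ changes $\mu_t$ on average by
\begin{equation}\label{eq:drift}
u_e\big(\mu_t(\cdot\mid x_e=1)-\mu_t(\cdot\mid x_e=0)\big)=\frac{u_e}{v_e}(x_e-p_e)\,\mu_t .
\end{equation}
Thus $\frac d{dt}m_t$ is the expectation of the sum of \eqref{eq:drift} over $e$.

Let $\kl$ denote the relative entropy of two Bernoulli laws, and put $I_t=\sum_e\kl(p_e+u_e\,|\,p_e)$. The chain rule gives $\frac d{dt}\E H(\nu_t\,|\,\mu_t)=-\E I_t$. Hence
\begin{equation}\label{eq:budget}
\int_0^{t_0}\E I_t\,dt\le H,\qquad\E H(\nu_{t_0}\,|\,\mu_{t_0})\le H .
\end{equation}
By Taylor's formula, $\kl(p_e+u_e\,|\,p_e)\ge u_e^2/(2(v_e+|u_e|))$.

Consider first the indices with $|u_e|\le v_e$. By \eqref{eq:linvar} and Lemma~\ref{lem:flow}, the sum of \eqref{eq:drift} over these indices is the divergence of a flow $J$ with
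\[
\|J\|_{\mu_t}^2\le2C_P\sum_{|u_e|\le v_e}\frac{u_e^2}{v_e}\le8C_PI_t .
\]
For each remaining index, \eqref{eq:drift} is the divergence of $|u_e|$ times an exchange coupling, oriented according to the sign of $u_e$. The sum $\tilde J$ of these flows satisfies
\[
\|\tilde J\|_1=2\sum_{|u_e|>v_e}|u_e|\le8I_t .
\]

Choose $J$ and $\tilde J$ once for each of the finitely many states of the revealing process, and let $J^t$ and $\tilde J^t$ be their expectations at time $t$. These are continuous in $t$. The Cauchy--Schwarz inequality gives $\|J^t\|_{m_t}^2\le\E\|J\|_{\mu_t}^2$. The same construction with $-u_e$ in place of $u_e$ gives flows for the reversed path. By Lemma~\ref{lem:path} and \eqref{eq:budget},
\begin{equation}\label{eq:step1}
\max\big(\cT(\mu,m_{t_0})^2,\ \cT(m_{t_0},\mu)^2\big)\le16(C_Pt_0+1)H .
\end{equation}

\emph{Step 2: transport from $\nu$ to $m_{t_0}$.} Given the state at time $t_0$, couple $X\sim\nu_{t_0}$ and $Y\sim\mu_{t_0}$ optimally for $\cT(\nu_{t_0},\mu_{t_0})$. Unconditionally, $Y\sim m_{t_0}$. Put $q_e=\P(X_e\ne Y_e\mid X,R)$. The pair $(X,R)$ determines the state, so $\E\sum_eq_e^2\le KH$ by \eqref{eq:budget}.

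We have $q_e=0$ for $e\notin R$, and $R$ is independent of $X$. Thus $\E[q_e\mid X]^2\le\varepsilon\,\E[q_e^2\mid X]$, and
\begin{equation}\label{eq:step2}
\cT(\nu,m_{t_0})^2\le\varepsilon KH .
\end{equation}

\emph{Step 3: transport from $m_{t_0}$ to $\nu$.} Now use couplings that are optimal for $\cT(\mu_{t_0},\nu_{t_0})$. Put $q_e=\P(X_e\ne Y_e\mid Y,R)$ and $\pi_e=\P(e\in R\mid Y)$. Again $\E\sum_eq_e^2\le KH$, and $q_e\le\one_{e\in R}$. Distinguishing the cases $\pi_e\le2\varepsilon$ and $\pi_e>2\varepsilon$, we get
\[
\E[q_e\mid Y]^2\le\min\big(\pi_e\E[q_e^2\mid Y],\ \pi_e^2\big)\le2\varepsilon\,\E[q_e^2\mid Y]+4(\pi_e-\varepsilon)^2 .
\]

Given $R$, the relative entropy of the law of $Y$ with respect to $\mu$ equals that of the marginals of $\nu$ and $\mu$ on $E\setminus R$. This is at most $H$. So the law of $(R,Y)$ has relative entropy at most $H$ with respect to $\mathrm{Law}(R)\otimes\mu$. Since $\mathrm{Law}(R)$ is a product measure, the chain rule and Pinsker's inequality give
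\[
H\ge\E\sum_e\kl(\pi_e\,|\,\varepsilon)\ge2\,\E\sum_e(\pi_e-\varepsilon)^2 .
\]
Therefore
\begin{equation}\label{eq:step3}
\cT(m_{t_0},\nu)^2\le(2\varepsilon K+2)H .
\end{equation}

\emph{Conclusion.} All three steps apply to any pinning in place of $\mu$. By \eqref{eq:step1}--\eqref{eq:step3} and the triangle inequality,
\[
\sqrt K\le\tfrac12\sqrt K+\sqrt2+4\sqrt{C_P\log8+1}.
\]
Since $K$ is finite, this gives $K\le4(4+\sqrt2)^2(C_P\log8+1)\le250(C_P+1)$.
\end{proof}

\subsection{The entropy method}\label{ss:entropy}

\begin{proof}[Proof of Theorem~\ref{thm:mlsi}]
Let $K=250(C_P+1)$, with $C_P$ from Theorem~\ref{thm:poincare}, and put $\rho=2K$. By \eqref{eq:slope} and the Cauchy--Schwarz inequality, all probability measures $\nu,\nu'$ on $\Omega$ satisfy
\[
\E_\nu f-\E_{\nu'}f\le\big(\E_\nu\Gamma(f)^2\big)^{1/2}\,\cT(\nu,\nu').
\]
Let $\nu$ be proportional to $e^f\mu$. Jensen's inequality and Theorem~\ref{thm:transport} give
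\[
H(\nu\,|\,\mu)\le\E_\nu f-\E_\mu f\le\big(K\,H(\nu\,|\,\mu)\,\E_\nu\Gamma(f)^2\big)^{1/2}.
\]
Hence $H(\nu\,|\,\mu)\le K\E_\nu\Gamma(f)^2$, which is \eqref{eq:mlsi+}. If instead $\nu$ is proportional to $e^{-f}\mu$, then $H(\nu\,|\,\mu)\le\E_\mu f-\E_\nu f$. The bound on $\cT(\mu,\nu)$ now gives $H(\nu\,|\,\mu)\le K\E_\mu\Gamma(f)^2$, which is \eqref{eq:mlsi-}.
\end{proof}

Herbst's argument, applied to \eqref{eq:mlsi+} and \eqref{eq:mlsi-} for the functions $\lambda f$ with $\lambda\ge0$, yields for $t>0$
\begin{equation}\label{eq:herbst}
\begin{aligned}
\mu(f-\E_\mu f\ge t)&\le\exp\Big(-\frac{t^2}{2\rho\max\Gamma(f)^2}\Big),\\
\mu(f-\E_\mu f\le-t)&\le\exp\Big(-\frac{t^2}{2\rho\,\E_\mu\Gamma(f)^2}\Big).
\end{aligned}
\end{equation}
We can now argue as \cite{SS21} does for the symmetric group.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g=d_T(\cdot,A)$. By \eqref{eq:chain}, $\Gamma(g^2)^2\le4g^2$. Since $g$ vanishes on $A$, the lower tail bound in \eqref{eq:herbst} for $g^2$ gives
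\[
\mu(A)\le\exp\big(-\E_\mu g^2/(8\rho)\big).
\]
Put $\Psi(\lambda)=\log\E_\mu e^{\lambda g^2}$. By \eqref{eq:mlsi+}, we have $(\Psi(\lambda)/\lambda)'\le2\rho\Psi'(\lambda)$ for $\lambda>0$. Integrating gives
\[
\Psi(\lambda)\le\frac{\lambda}{1-2\rho\lambda}\,\E_\mu g^2\qquad\text{for }0<\lambda<\frac1{2\rho}.
\]
At $\lambda=1/(10\rho)$ the right-hand side equals $\E_\mu g^2/(8\rho)$. This proves \eqref{eq:tal} with $C=10\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twolevel}]
By \cite[Proposition~1.3]{SS21}, inequality \eqref{eq:mlsi+} and the first inequality in \eqref{eq:chain} imply the stated bound for the upper tail, without the factor $2$. For the lower tail, \eqref{eq:herbst} is stronger.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
The absolute values of the coordinates of a subgradient form a slope of $f$. Hence $\Gamma(f)\le L$, and \eqref{eq:herbst} applies.
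\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:HW}]
Write $A=A_+-A_-$, where $A_\pm$ are the positive and negative spectral parts, and let $Q_\pm$ be the corresponding quadratic forms. They are convex, so $\Gamma(Q_\pm)\le g_\pm:=2|A_\pm(x-p)|$. The functions $g_\pm$ are convex and $2\|A\|_{\mathrm{op}}$-Lipschitz. By \eqref{eq:linvar},
\[
\E_\mu g_\pm^2\le4\E_\mu|A(x-p)|^2\le8\sigma^2 .
\]
Apply Corollary~\ref{cor:twolevel} to $Q_+$ and $Q_-$ at level $t/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forest}]
In a finite network, let $F\subseteq E$, let $A\subseteq\{0,1\}^F$ be nonempty, and put $\tilde A=\{x:x|_F\in A\}$. Then $d_T(x|_F,A)\le d_T(x,\tilde A)$, so \eqref{eq:tal} passes to the marginal on $F$. For fixed $F$ and $A$, the left-hand side of \eqref{eq:tal} is continuous in the measure. The inequality therefore passes to weak limits.
\end{proof}

\begin{thebibliography}{BLM09}

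\bibitem[Ad15]{Ad15} R.~Adamczak, \emph{A note on the Hanson--Wright inequality for random vectors with dependencies}, Electron. Commun. Probab. 20 (2015), no.~72.

\bibitem[AP21]{AP21} R.~Adamczak and B.~Polaczyk, \emph{Concentration inequalities for some negatively dependent binary random variables}, arXiv:2108.12636.

\bibitem[AS19]{AS19} R.~Adamczak and M.~Strzelecki, \emph{On the convex Poincar\'e inequality and weak transportation inequalities}, Bernoulli 25 (2019); arXiv:1703.01765.

\bibitem[BBL09]{BBL09} J.~Borcea, P.~Br\"and\'en and T.~M.~Liggett, \emph{Negative dependence and the geometry of polynomials}, J. Amer. Math. Soc. 22 (2009).

\bibitem[BG99]{BG99} S.~G.~Bobkov and F.~G\"otze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. 163 (1999).

\bibitem[BLM09]{BLM09} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{On concentration of self-bounding functions}, Electron. J. Probab. 14 (2009).

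\bibitem[BP93]{BP93} R.~Burton and R.~Pemantle, \emph{Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances}, Ann. Probab. 21 (1993).

\bibitem[CE22]{CE22} Y.~Chen and R.~Eldan, \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, Proc. FOCS 2022.

\bibitem[CGM21]{CGM21} M.~Cryan, H.~Guo and G.~Mousa, \emph{Modified log-Sobolev inequalities for strongly log-concave distributions}, Ann. Probab. 49 (2021).

\bibitem[Er26]{Er26} E.~Ercan, \emph{Lorentzian entropy, subgaussian matrix concentration, and sharp functional inequalities for all matroids}, arXiv:2611.00626.

\bibitem[FM92]{FM92} T.~Feder and M.~Mihail, \emph{Balanced matroids}, Proc. STOC 1992.

\bibitem[HS23]{HS23} J.~Hermon and J.~Salez, \emph{Modified log-Sobolev inequalities for strong-Rayleigh measures}, Ann. Appl. Probab. 33 (2023).

\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

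\bibitem[LY93]{LY93} S.-L.~Lu and H.-T.~Yau, \emph{Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics}, Comm. Math. Phys. 156 (1993).

\bibitem[Ly03]{Ly03} R.~Lyons, \emph{Determinantal probability measures}, Publ. Math. Inst. Hautes \'Etudes Sci. 98 (2003).

\bibitem[Mar96]{Mar96} K.~Marton, \emph{A measure concentration inequality for contracting Markov chains}, Geom. Funct. Anal. 6 (1996).

\bibitem[PP14]{PP14} R.~Pemantle and Y.~Peres, \emph{Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures}, Combin. Probab. Comput. 23 (2014).

\bibitem[SRS18]{SRS18} A.~Schild, S.~Rao and N.~Srivastava, \emph{Localization of electrical flows}, Proc. SODA 2018; arXiv:1708.01632.

\bibitem[SS21]{SS21} H.~Sambale and A.~Sinulis, \emph{Modified log-Sobolev inequalities and two-level concentration}, ALEA Lat. Am. J. Probab. Math. Stat. 18 (2021). Numbering refers to the arXiv version.

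\bibitem[Tal95]{Tal95} M.~Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. 81 (1995).

\end{thebibliography}
\end{document}
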